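# Nonlinear stability of the Hadamard–Rybczynski drop, with the sharp threshold $\mathrm{Bo}^{-3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spherical drop translating under gravity in three-dimensional Stokes flow is nonlinearly asymptotically stable for every positive surface tension and every viscosity ratio in $(0,\infty)$. No symmetry is assumed. As the Bond number $\mathrm{Bo}$ tends to infinity, the amplitude needed to leave a fixed small $C^1$ neighbourhood of the spheres is of exact order $\mathrm{Bo}^{-3}$. The amplitude needed to lose convexity is of exact order $\mathrm{Bo}^{-4}$. Without surface tension the sphere is nonlinearly unstable in $C^1$.

## 1. Introduction

### 1.1 The problem

A drop $\Omega(t)\subset\mathbb R^3$ of viscosity $\lambda\in(0,\infty)$ moves through an unbounded fluid of viscosity $1$. Inertia is neglected, and the drop has the volume of the unit ball $B$. The Bond number is
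$$\mathrm{Bo}=\frac{|\text{density difference}|\cdot\text{gravity}\cdot\text{radius}^2}{\text{surface tension}}\in[0,\infty].$$
Let the net buoyancy point along $e_3$. Choose the unit of time so that surface tension and buoyancy have strengths
$$\sigma=(1+\mathrm{Bo})^{-1},\qquad b=1-\sigma .$$

Let $\Gamma=\partial\Omega$ have outer normal $n$, and let $H$ be the sum of its principal curvatures. Put $\mu_\Omega=1+(\lambda-1)1_\Omega$, and let $Du$ be the symmetric gradient. The flow $(u,p)\in\dot H^1(\mathbb R^3)\times L^2(\mathbb R^3)$, where $\dot H^1\subset L^6$, is the unique solution of
$$\operatorname{div}u=0,\qquad \int(2\mu_\Omega Du-pI):\nabla v\,dx=\int_\Gamma(bx_3-\sigma H)\,v\cdot n\,dS\quad\forall v\in\dot H^1. \tag{1.1}$$
The interface moves with normal velocity $u\cdot n$. Hadamard and Rybczynski [1] found in 1911 that the ball translates rigidly with velocity $Ue_3$, where
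$$U=2(1+\lambda)\kappa b,\qquad \kappa=\frac1{3(2+3\lambda)} .$$

### 1.2 Previous results

The linear modal analysis of Kojima, Hinch and Acrivos [2] predicts stability for every $\sigma>0$. Simulations by Koh and Leal [3] and Pozrikidis [4] show that finite perturbations nevertheless produce tails and cavities when the surface tension is weak. Gallino, Zhu and Gallaire [5] related this to transient growth and computed critical amplitudes numerically.

Without gravity, the stability of spheres in Stokes flow is classical; see [6]. For $\sigma=0$ and $\lambda=1$, (1.1) is the patch problem for the transport–Stokes system [7]. There, Bonnivard and Mecherbet [8] proved instability within the class of all probability measures by a scaling argument. For patches with a perturbed surface their evidence is numerical.

For Darcy flow, Gancedo, García-Juárez, Patel and Strain [9] proved stability of translating bubbles at critical regularity in two dimensions. With Haziot they treated three dimensions and equal viscosities [10]. These theorems hold at each fixed Bond number and do not determine a sharp threshold.

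For (1.1), I know of no earlier proof of nonlinear stability at arbitrary Bond number. I also know of no rigorous determination of the threshold, and no proof of nonlinear instability among patches when $\sigma=0$.

### 1.3 New results

For $\omega\in S^2$ write $z=\omega_3$, and let $\Pi_l$ project onto spherical harmonics of degree $l$. On functions of $\omega$, $\nabla$ is the spherical gradient. We describe the drop by
$$\Omega(t)=\mathbf c(t)+\Omega_{h(t)},\qquad \Omega_h=\{r\omega:0\le r<\rho(\omega)\},\qquad \rho=(1+3h)^{1/3}.$$
The volume constraint says that $h$ has mean zero. The motion of the pole $\mathbf c$ only fixes the parametrization. We choose $\dot{\mathbf c}=Ue_3+\ell(h)$, where $\ell(h)\in\mathbb R^3$ is defined by
$$\ell(h)\cdot\omega=\sigma\Pi_1h+b\,\frac{3\lambda^2-\lambda+8}{3(2+3\lambda)^2}\,\Pi_1(z\,\Pi_2h). \tag{1.2}$$
If $u$ solves (1.1) for $\Omega_h$, the evolution is
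$$\partial_th=\mathcal F(h):=\big(u(\rho\omega)-Ue_3-\ell(h)\big)\cdot\nu,\qquad \nu=\rho^2\omega-\rho^{-1}\nabla h . \tag{1.3}$$
Here $\nu\,d\omega=n\,dS$, so $\mathcal F(h)$ has mean zero. A *solution* is a function $h\in C_tH^{7/2}\cap C^1_tH^{5/2}$ satisfying (1.3). Its interface is of class $C^2$.

**Theorem 1 (stability).** For each $\lambda\in(0,\infty)$ there are $\delta_0,c,C>0$, independent of $\sigma\in(0,1]$, with the following property. If $h_0\in H^4(S^2)$ has mean zero and
$$E_0:=\sigma^{-3}\|h_0\|_{H^{-1}}+\sigma^2\|h_0\|_{H^4}\le\delta_0,$$
then (1.3) has a unique global solution with datum $h_0$, and
$$\sigma^{-3}\|h(t)\|_{H^{-1}}+\sigma^2\|h(t)\|_{H^4}+\sum_{j=0}^2\sigma^{j-1}\|\nabla^jh(t)\|_\infty\le CE_0e^{-c\sigma t}.$$
Moreover, $|\mathbf c(t)-Ute_3-\mathbf c_\infty|\le C\sigma^2E_0e^{-c\sigma t}$ for some $\mathbf c_\infty\in\mathbb R^3$.

The exponent $3$ is attained by every perturbation other than an infinitesimal translation.

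**Theorem 2 (amplification).** Let $g\in H^4(S^2)$ have mean zero, with $g\ne\Pi_1g$. There is $K=K(g,\lambda)\ge2$ with the following property. Suppose $\sigma\ge0$, $\varepsilon>0$ and
$$\vartheta_*:=K\max(\sigma,\varepsilon^{1/3})\le 1/K .$$
Put $\vartheta(t)=e^{-b\kappa t}$. The solution with datum $\varepsilon g$ exists and is unique as long as $\vartheta(t)\ge\vartheta_*$. Whenever $\vartheta_*\le\vartheta(t)\le1/K$,
$$\|h(t)\|_\infty\asymp\varepsilon\vartheta(t)^{-2},\qquad \|\nabla h(t)\|_\infty\asymp\varepsilon\vartheta(t)^{-3},$$
with constants depending only on $g$ and $\lambda$.

**Corollary 3.** Fix such a $g$. There are $c,C>0$, depending only on $g$ and $\lambda$, such that for all sufficiently small $\sigma\ge0$ and $\varepsilon>0$:

1. If $\varepsilon\le c\sigma^3$, then $\sup_t\|\nabla h(t)\|_\infty\asymp\varepsilon\sigma^{-3}$.
2. If $\varepsilon\ge\sigma^3$, then $\|\nabla h(t)\|_\infty\ge c$ at a time $t=\frac1{3b\kappa}\log\frac1\varepsilon+O(1)$. In particular, for $\sigma=0$ the sphere is nonlinearly unstable in $C^1$, modulo translations.
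3. The drop stays convex for all time if $\varepsilon\le c\sigma^4$, and loses convexity if $\varepsilon\ge C\sigma^4$.

The threshold concerns departure from a fixed $C^1$ neighbourhood. We do not claim that drops above it break up or never return.

### 1.4 Method and conventions

The starting idea comes from [9]. One uses polar coordinates about a pole driven by a linear feedback that damps the translation modes. Gravity then couples only neighbouring modes, and a change of basis deals with it at any Bond number. The variable $h=(\rho^3-1)/3$ appears in [10].

In [9] the coupling is triangular and of lower order than surface tension. Here it is tridiagonal and of the same order. We show that a diagonal change of basis makes it exactly skew-symmetric, in a norm equivalent to $H^{-1}$. We then estimate the nonlinearity in $H^{-1}$ with no loss in $\sigma$, using the Lorentz reciprocal identity and a cancellation in the interfacial strain.

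Constants may depend on $\lambda$, but never on $\sigma$, $\varepsilon$ or the length scale $\vartheta$. We use
$$\|f\|_{H^r}^2=\sum_l(1+l(l+1))^r\|\Pi_lf\|_{L^2}^2 .$$
Superscripts $-$ and $+$ denote the inner and outer sides of $S^2$. The space $\mathbf H^k$ consists of functions on $\mathbb R^3$ that are $H^k$ on each side. Standard trace, interpolation and Moser product estimates are used freely.

## 2. Stokes flow around the unit sphere

**Lemma 4.** Let $k\ge0$ and $F\in H^{k-1/2}(S^2)$. Let $G=(G_0,G_1)\in\mathbf H^k$ be supported in $|x|\le2$. The problem
$$\operatorname{div}V=G_0,\qquad\int(2\mu_BDV-\pi I):\nabla v=\int_{S^2}F\cdot v+\int G_1:\nabla v\quad\forall v\in\dot H^1$$
has a unique solution in $\dot H^1\times L^2$. The pair $\mathcal R(F,G):=(\nabla V,\pi)$ satisfies
$$\|\mathcal R(F,G)\|_{\mathbf H^k}\lesssim\|F\|_{H^{k-1/2}}+\|G\|_{\mathbf H^k}.$$

*Proof.* For $k=0$, subtract $\nabla\Delta^{-1}G_0$ and apply Korn's inequality and Lax–Milgram on divergence-free fields. The pressure is obtained and bounded by testing with $\nabla\Delta^{-1}q$, $q\in L^2$.

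Let $k$ be a positive integer. The problem commutes with rotations, so difference quotients bound all rotational derivatives of $(\nabla V,\pi)$ up to order $k$. Near $S^2$, on either side, the divergence equation determines $\partial_r^2V_r$. The radial momentum equation then determines $\partial_r\pi$, and the tangential ones determine $\partial_r^2V_\tau$. Induction on the number of radial derivatives gives the estimate near $S^2$, and interior estimates give it elsewhere. Non-integer $k$ follows by interpolation, after inserting a fixed cutoff in front of $G$. ∎

For $\varphi$ of mean zero, let $w^\varphi$ be the velocity for $F=\varphi\omega$ and $G=0$. We compute it by Lamb's classical method.

Let $\varphi=Y$ have degree $l\ge1$, and put $\Lambda=l(l+1)$. Take
$$w=R(r)Y\omega+\Lambda^{-1}(rR'+2R)\nabla Y,$$
with $R\in\operatorname{span}(r^{l-1},r^{l+1})$ inside and $R\in\operatorname{span}(r^{-l},r^{-l-2})$ outside. The profiles $r^{l+1}$ and $r^{-l}$ have pressures $\lambda\frac{4l+6}{l}r^lY$ and $\frac{4l-2}{l+1}r^{-l-1}Y$. The other two have zero pressure.

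On $S^2$ write $w=\alpha_lY\omega+\beta_l\nabla Y$ and $\gamma_l=R'(1)=\Lambda\beta_l-2\alpha_l$. The normal, mixed and tangential parts of the strain there are
$$D_{rr}w=\gamma_lY,\qquad 2D_{r\tau}w^\pm=s_l^\pm\nabla Y,\qquad D_{\tau\tau}w=\beta_l\nabla^2Y+\alpha_lYI_\tau, \tag{2.1}$$
where
$$\Lambda s_l^\pm=\big(R''+2R'+(\Lambda-2)R\big)(1^\pm). \tag{2.2}$$
Substitution gives
$$s_l^-=(2l+1)\beta_l-\frac{3\alpha_l}{l},\qquad s_l^+=-(2l+1)\beta_l+\frac{3\alpha_l}{l+1}.$$
The stress conditions are $s_l^+=\lambda s_l^-$ and
$$\lambda\,\frac{(2l+3)(l-1)\alpha_l-3\gamma_l}{l}+\frac{(2l-1)(l+2)\alpha_l-3\gamma_l}{l+1}=1 .$$
Put
$$P_l=2(l^2-1)\lambda+2l^2+1,\qquad Q_l=(2l^2+4l+3)\lambda+2l(l+2).$$
The solution is
$$\begin{aligned}\alpha_l&=\frac{(1+\lambda)(2l+1)\Lambda}{P_lQ_l},&\beta_l&=\frac{3((l+1)\lambda+l)}{(1+\lambda)(2l+1)\Lambda}\,\alpha_l,\\ \gamma_l&=-\frac{(l-1)\lambda+l+2}{(1+\lambda)(2l+1)}\,\alpha_l,&s_l^-&=-\frac{3\alpha_l}{(1+\lambda)\Lambda}.\end{aligned} \tag{2.3}$$
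Thus $\alpha_l\asymp l^{-1}$, $\gamma_l=O(l^{-1})$ and $\beta_l,s_l^\pm=O(l^{-3})$. By (2.1),
$$\|(Dw^\varphi)^\pm\|_{L^\infty(S^2)}\lesssim\|(Dw^\varphi)^\pm\|_{H^2(S^2)}\lesssim\|\varphi\|_{H^1}. \tag{2.4}$$
This is one derivative better than Lemma 4 gives, and it is the cancellation mentioned above.

The Hadamard–Rybczynski flow is $u_0=bw^z$. For $l=1$, (2.3) gives $b\alpha_1=U$ and $s_1^-=-3\kappa$. On $S^2$,
$$u_0-Ue_3=-b\kappa\nabla z,\qquad D_{rr}u_0=-2b\kappa z,\qquad D_{\tau\tau}u_0=b\kappa zI_\tau . \tag{2.5}$$
Since $\operatorname{tr}Dw=0$ and $s_1^+s_l^-=s_1^-s_l^+$, for $w=w^Y$ we get
$$Du_0^-:Dw^+=Du_0^+:Dw^-=-3b\kappa\big(\gamma_l\,zY+\tfrac12s_l^+\nabla z\cdot\nabla Y\big). \tag{2.6}$$

## 3. The linear operator

Fix an azimuthal order $m\ge0$ and a type, cosine or sine. The corresponding real orthonormal harmonics $Y_l$, $l\ge m$, satisfy
$$zY_l=\zeta_lY_{l+1}+\zeta_{l-1}Y_{l-1},\qquad\nabla z\cdot\nabla Y_l=-l\zeta_lY_{l+1}+(l+1)\zeta_{l-1}Y_{l-1}, \tag{3.1}$$
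where $\zeta_l=\big(\frac{(l+1)^2-m^2}{4(l+1)^2-1}\big)^{1/2}$.

Section 5 will show that gravity contributes $b\int h\,(p_l\,zY+q_l\nabla z\cdot\nabla Y)$ to the linearization of $\langle\mathcal F(h),Y\rangle$. The coefficients, evaluated with (2.3), are
$$\begin{aligned}p_l&:=\alpha_l+6\kappa(\lambda-1)\gamma_l=3\kappa\Lambda\,\frac{(4l+5)\lambda^2+(10l-1)\lambda+6(l+1)}{P_lQ_l},\\ q_l&:=-\kappa+\beta_l+3\kappa(\lambda-1)s_l^+=-\kappa+9\kappa\,\frac{(l+2)\lambda^2+(7l+3)\lambda+2l}{P_lQ_l}.\end{aligned} \tag{3.2}$$
In view of (3.1), set $m_l^\downarrow=p_l-lq_l$ and $m_l^\uparrow=-p_l-(l+1)q_l$. Explicitly,
$$\begin{aligned}m_l^\downarrow&=\kappa l\left(1+3\,\frac{(4l^2+6l-1)\lambda^2+(10l^2-12l-10)\lambda+6(l^2+l+1)}{P_lQ_l}\right),\\ m_l^\uparrow&=\kappa(l+1)\left(1-\frac{3(2\lambda+3)}{P_l}\right)=\frac{2\kappa(1+\lambda)(l+1)(l^2-4)}{P_l}.\end{aligned}$$
The fraction in (1.2) equals $m_1^\downarrow$. We read off that $m_2^\uparrow=0$, that $m_l^\downarrow>0$ and $m_{l+1}^\uparrow>0$ for $l\ge2$, and that
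$$m_l^\downarrow=\kappa l+O(l^{-1}),\qquad m_l^\uparrow=\kappa(l+1)+O(l^{-1}). \tag{3.3}$$

On functions of mean zero define
$$Lf=\sum_{l\ge2}\big(m_l^\downarrow\,\Pi_l(z\Pi_{l+1}f)-m_l^\uparrow\,\Pi_l(z\Pi_{l-1}f)\big),\qquad Af=\sum_{l\ge1}a_l\Pi_lf,$$
where $a_1=1$ and $a_l=(l-1)(l+2)\alpha_l$ for $l\ge2$. Thus $a_l\asymp l$. Define positive weights and an inner product by
$$W_1=W_2=1,\qquad W_{l+1}=W_l\,\frac{m_l^\downarrow}{m_{l+1}^\uparrow}\quad(l\ge2),\qquad\langle f,f'\rangle_W=\sum_lW_l\langle\Pi_lf,\Pi_lf'\rangle .$$

**Lemma 5.** On functions of mean zero:

1. $\|f\|_W\asymp\|f\|_{H^{-1}}$ and $\langle Lf,f\rangle_W=0$.
2. For $r\ge0$, $|\langle Lf,f\rangle_{H^r}|\le(r+1)\kappa\|f\|_{H^r}^2+C_r\|f\|_{H^{r-1/2}}^2$.
3. The map $f\mapsto Lf-\kappa\operatorname{div}(f\nabla z)$ is bounded on $H^{-1}$.

*Proof.* By (3.3), $W_{l+1}/W_l=\frac l{l+2}(1+O(l^{-2}))$, so $W_l\asymp l^{-2}$. For any weights $d_l$,
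$$\sum_ld_l\langle\Pi_lLf,f\rangle=\sum_{l\ge2}(d_lm_l^\downarrow-d_{l+1}m_{l+1}^\uparrow)\langle z\Pi_{l+1}f,\Pi_lf\rangle .$$
For $d_l=W_l$ the bracket vanishes. For $d_l=(1+l(l+1))^r$ it equals $-\kappa d_l(2r+2+O(l^{-1}))$. By (3.1),
$$|\langle z\Pi_{l+1}f,\Pi_lf\rangle|\le\big(\tfrac14+Cl^{-2}\big)\big(\|\Pi_lf\|_{L^2}^2+\|\Pi_{l+1}f\|_{L^2}^2\big),$$
which gives (2). Finally, by (3.1), $\operatorname{div}(f\nabla z)$ has the form of $Lf$ with coefficients $l$ and $l+1$, summed over $l\ge1$. So (3) follows from (3.3). ∎

## 4. Nonlinear estimates at a length scale $\vartheta$

For $0<\vartheta\le1$, $f$ on $S^2$ and $G$ on $\mathbb R^3$, set
$$[f]_r=\vartheta^{r-2}\|f\|_{H^r},\qquad|f|_r=[f]_{1/2}+[f]_r\quad(r\ge\tfrac12),$$
$$\|G\|_{(k)}=\vartheta^{-3/2}\big(\|G\|_{L^2}+\vartheta^k\|G\|_{\mathbf H^k}\big).$$
The function $r\mapsto[f]_r$ is log-convex. The Gagliardo–Nirenberg and Moser inequalities give
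$$\begin{gathered}\|\nabla^jf\|_\infty\lesssim\vartheta^{1-j}|f|_r\quad(r>j+1),\qquad\vartheta|\nabla f|_r\lesssim|f|_{r+1},\\ |ff'|_r\lesssim\|f\|_\infty|f'|_r+\|f'\|_\infty|f|_r .\end{gathered} \tag{4.1}$$
So $\vartheta|\cdot|_r$ for $r>1$ is an algebra norm controlling $L^\infty$, uniformly in $\vartheta$. The same holds for $\|\cdot\|_{(k)}$ when $k\ge2$.

Let $\mathcal D$ be a fixed first-order differential operator on $S^2$. Lemma 4 and the trace theorem, each used at levels $0$ and $k$, give
$$\|\mathcal R(\mathcal Df,G)\|_{(k)}\lesssim|f|_{k+1/2}+\|G\|_{(k)},\qquad\big|V|_{S^2}\big|_{k+1/2}\lesssim\|\nabla V\|_{(k)} . \tag{4.2}$$

Fix a linear extension operator $\operatorname{Ext}:H^{k+1/2}(S^2)\to H^{k+1}(\mathbb R^3)$, $0\le k\le7/2$, whose values are supported in $\frac12<|x|<2$. Put
$$X(x)=x+\xi(x),\qquad\xi=\operatorname{Ext}(\rho-1)\,\frac x{|x|},\qquad V=u\circ X-u_0 .$$
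For $|h|_3$ small, $\|\nabla\xi\|_\infty\le\frac12$. Then $X$ is a diffeomorphism that preserves rays and maps $B$ onto $\Omega_h$.

**Proposition 6.** There is $\delta_1>0$, independent of $\vartheta$, with the following property. The nonlinear part $N(h)=\mathcal F(h)-\mathcal F'(0)h$ can be written
$$N(h)=b\big(\mathbf v(h)\cdot\nabla h+N^{\rm g}(h)\big)+\sigma N^{\rm c}(h),$$
with $\mathbf v$ tangent to $S^2$, where:

1. For $s\in\{3,\frac72,4\}$, the maps $\mathbf v$ and $N^{\rm g}$ are Lipschitz in $|\cdot|_s$ on the ball $|h|_s\le\delta_1$. There $|\mathbf v|_s\lesssim|h|_s$ and $|N^{\rm g}|_s\lesssim|h|_s^2$.
2. If $|h|_{7/2},|h'|_{7/2}\le\delta_1$, then
$$\vartheta|N^{\rm c}(h)-N^{\rm c}(h')|_{5/2}\lesssim(|h|_{7/2}+|h'|_{7/2})\,|h-h'|_{7/2}.$$
3. If $|h|_4\le\delta_1$, then $\vartheta|N^{\rm c}(h)|_{7/2}\lesssim|h|_4|h|_{9/2}$.
4. If $|h|_4\le\delta_1$ and $\sigma\le\vartheta$, then $\|\nabla V\|_{(2)}+\|\nabla\xi\|_{(2)}\lesssim|h|_4$ and $[N(h)]_{1/2}\lesssim|h|_4^2$.

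*Proof.* Problem (1.1) is linear in $(b,\sigma)$. Split $V=bV^{\rm g}+\sigma V^{\rm c}$ and $\ell=b\ell^{\rm g}+\sigma\ell^{\rm c}$ accordingly.

Pulled back to $S^2$, the forces $x_3n\,dS$ and $-Hn\,dS$ have densities
$$F^{\rm g}(h)=z\big((1+3h)\omega-\nabla h\big),\qquad F^{\rm c}(h)=\operatorname{div}_{S^2}\mathcal M(\omega,h,\nabla h).$$
The second formula is the divergence form of $-Hn=\Delta_\Gamma x$. The tensor $\mathcal M$ is smooth in $\omega$ and analytic in $(h,\nabla h)$ near $0$. In both cases $F(h)-F(0)=\mathcal Df$, with
$$f^{\rm g}=h,\qquad f^{\rm c}=\mathcal M(\omega,h,\nabla h)-\mathcal M(\omega,0,0).$$

Change variables by $X$ in (1.1). Each gradient is multiplied by $(I+\nabla\xi)^{-1}$, and the measure by $\det(I+\nabla\xi)$. For either force, let $\mathcal Y_0$ be the pair (velocity gradient, pressure) at $h=0$. Let $\mathcal Y_0+\mathcal Y$ be the corresponding pair for the pulled-back velocity and pressure. Then
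$$\mathcal Y=\mathcal R\big(\mathcal Df,\ \mathcal B(\nabla\xi)(\mathcal Y_0+\mathcal Y)\big). \tag{4.3}$$
On each side of $S^2$, $\mathcal Y_0$ is smooth, and $\mathcal B$ is an analytic matrix function with $\mathcal B(0)=0$.

For $2\le k\le7/2$ and $|h|_{k+1/2}$ small, we have
$$\|\mathcal B(\nabla\xi)\|_{(k)}\lesssim\|\nabla\xi\|_{(k)}\lesssim|h|_{k+1/2}.$$
By (4.2), equation (4.3) is therefore solved by a Neumann series, also for complex $h$. By (4.1), $\vartheta|f^{\rm c}|_{5/2}\lesssim|h|_{7/2}$. Hence the maps
$$h\mapsto\mathcal Y^{\rm g}\ \text{ from }|\cdot|_s\text{ to }\|\cdot\|_{(s-1/2)},\qquad h\mapsto\vartheta\mathcal Y^{\rm c}\ \text{ from }|\cdot|_{7/2}\text{ to }\|\cdot\|_{(2)}$$
vanish at $0$ and are holomorphic and bounded on a ball. The radius and the bound do not depend on $\vartheta$.

Put $\tilde V^\bullet=V^\bullet|_{S^2}-\ell^\bullet(h)$ for $\bullet\in\{{\rm g},{\rm c}\}$, and let a subscript $1$ denote the part linear in $h$. By (1.3) and (2.5), the stated decomposition holds with
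$$\mathbf v=\kappa(\rho^{-1}-1)\nabla z-\rho^{-1}\tilde V^{\rm g}_\tau,\qquad N^{\rm g}=(\rho^2\tilde V^{\rm g}-\tilde V_1^{\rm g})\cdot\omega,$$
$$N^{\rm c}=(\tilde V^{\rm c}-\tilde V_1^{\rm c})\cdot\omega+\tilde V^{\rm c}\cdot(\nu-\omega).$$
By (4.1) and (4.2), the maps $\mathbf v$, $N^{\rm g}$ and $\vartheta N^{\rm c}$ are uniformly bounded and holomorphic in the norms of (1) and (2). They vanish at $0$ to orders at least $1$, $2$ and $2$. Cauchy's estimates on a smaller ball give (1) and (2). Statement (4) follows from these bounds and $|\mathbf v\cdot\nabla h|_3\lesssim|\mathbf v|_3|h|_4$.

For (3), Moser's estimate gives
$$\vartheta|f^{\rm c}|_{7/2}\lesssim|h|_{9/2},\qquad\vartheta|f^{\rm c}-f^{\rm c}_1|_{7/2}\lesssim\|h\|_{W^{1,\infty}}|h|_{9/2}.$$
Use (4.3) at level $k=3$, and then subtract its linear part. This yields
$$\vartheta|\tilde V^{\rm c}|_{7/2}\lesssim|h|_{9/2},\qquad\vartheta|\tilde V^{\rm c}-\tilde V^{\rm c}_1|_{7/2}\lesssim|h|_4|h|_{9/2}.$$
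Also $\|\tilde V^{\rm c}\|_\infty+\|\nu-\omega\|_\infty\lesssim|h|_4$ and $\vartheta|\nu-\omega|_{7/2}\lesssim|h|_{9/2}$. The product estimate in (4.1) finishes the proof. ∎

## 5. The linearization and the $H^{-1}$ estimate

**Proposition 7.** On functions of mean zero, $\mathcal F'(0)=bL-\sigma A$. If $\sigma\le\vartheta$ and $\mathsf e:=[h]_0+[h]_4$ is sufficiently small, then
$$\|N(h)\|_{H^{-1}}\lesssim\vartheta^3\mathsf e^2 .$$

*Proof.* Let $\varphi$ be smooth with mean zero and $\|\varphi\|_{H^1}+\vartheta^3\|\varphi\|_{H^4}\le1$. We will show
$$|\langle\mathcal F(h)-(bL-\sigma A)h,\varphi\rangle|\lesssim\vartheta^3\mathsf e^2 . \tag{5.1}$$
This identifies $\mathcal F'(0)$. By duality it also bounds the part of $N(h)$ of degree at most $1/\vartheta$. The remaining part has $H^{-1}$ norm at most $C\vartheta^3[N(h)]_{1/2}$, which is controlled by Proposition 6(4). So (5.1) suffices.

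We use throughout that
$$\|h\|_{L^2}\le\vartheta^2\mathsf e,\qquad\|\nabla h\|_{L^2}+\|h\|_\infty\lesssim\vartheta\mathsf e,\qquad \|\nabla h\|_\infty\lesssim\mathsf e.$$

*Step 1: the test flow.* Put $w=w^\varphi$. Lemma 4 gives $\|\nabla w\|_{\mathbf H^k}\lesssim\vartheta^{3/2-k}$ for $k=2,3,4$. By Agmon's inequality, on each side of $S^2$,
$$\|\nabla w\|_\infty+\|\nabla^2w\|_\infty\lesssim\vartheta^{-1},\qquad\|\nabla^3w\|_\infty\lesssim\vartheta^{-2}. \tag{5.2}$$
Together with (2.4), this gives
$$|Dw(r\omega)|\lesssim1\qquad\text{for }|r-1|\le\vartheta/2 . \tag{5.3}$$

*Step 2: an exact identity.* Let $\Omega=\Omega_h$, $\chi=1_\Omega-1_B$ and $\Phi(x)=\varphi(x/|x|)$. The divergence theorem gives
$$\langle\mathcal F(h),\varphi\rangle=\int_{S^2}\varphi\,(u-\dot{\mathbf c})\cdot\omega+\int\chi\,(u-\dot{\mathbf c})\cdot\nabla\Phi\,dx .$$
Test the equation for $w$ with $u$, and (1.1) with $w$. This gives
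$$\int_{S^2}\varphi\,u\cdot\omega=b\int_\Omega w_3-\sigma\int_\Gamma\operatorname{div}_\Gamma w-2(\lambda-1)\int\chi\,Du:Dw .$$
Moreover, $b\int_Bw_3=b\int_{S^2}z\,w\cdot\omega=U\int_{S^2}z\varphi$. Hence
$$\langle\mathcal F(h),\varphi\rangle=-\int_{S^2}\varphi\,\ell(h)\cdot\omega+\int\chi\,\mathcal G\,dx-\sigma\int_\Gamma\operatorname{div}_\Gamma w, \tag{5.4}$$
where
$$\mathcal G=(u-\dot{\mathbf c})\cdot\nabla\Phi+bw_3-2(\lambda-1)Du:Dw .$$

*Step 3: the volume term.* Set $\Xi=(\nabla u)\circ X-\nabla u_0$. Proposition 6(4) gives $\|\Xi\|_{(2)}\lesssim\mathsf e$. Let
$$\Xi^*(\omega)=\sup_{0<|r-1|<1/2}|\Xi(r\omega)|.$$
The one-dimensional Sobolev inequality and the Gagliardo–Nirenberg inequality yield
$$\|\Xi^*\|_{L^2(S^2)}\lesssim\|\Xi\|_{L^2}^{1/2}\|\Xi\|_{\mathbf H^1}^{1/2}\lesssim\vartheta\mathsf e,\qquad\|V\|_\infty\lesssim\|V\|_{L^6}^{2/3}\|\nabla V\|_\infty^{1/3}\lesssim\vartheta\mathsf e .$$

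Let $x=r\omega$ with $r$ strictly between $1$ and $\rho(\omega)$. Then $x$ and $X^{-1}(x)$ lie on the ray through $\omega$, within $C|h(\omega)|$ of $\omega$, and on opposite sides of $S^2$. By (2.6), the function
$$\mathcal G_0=-b\kappa\nabla z\cdot\nabla\varphi+bw_3-2(\lambda-1)Du_0^\mp:Dw^\pm\qquad\text{on }S^2$$
is the same for both choices of sign. Using (2.5), (5.2), (5.3) and $|\ell(h)|\lesssim\|h\|_{L^2}$, we obtain
$$|\mathcal G(x)-\mathcal G_0(\omega)|\lesssim\vartheta\mathsf e\,|\nabla\varphi(\omega)|+\vartheta^{-1}|h(\omega)|+\Xi^*(\omega).$$
The right side has $L^2(S^2)$ norm $O(\vartheta\mathsf e)$. Since $\int_1^\rho r^2dr=h$,
$$\int\chi\,\mathcal G\,dx=\int_{S^2}h\,\mathcal G_0+O(\vartheta^3\mathsf e^2). \tag{5.5}$$
By (2.6) and (3.2),
$$\mathcal G_0=b\sum_l\big(p_l\,z\Pi_l\varphi+q_l\nabla z\cdot\nabla\Pi_l\varphi\big).$$

*Step 4: the surface term.* The field $w$ is Lipschitz and divergence free. Thus $\operatorname{div}_\Gamma w=-n\cdot Dw\,n$ almost everywhere on $\Gamma$, with the outer value of $Dw$ where $h>0$ and the inner value where $h\le0$. Therefore
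$$\int_\Gamma\operatorname{div}_\Gamma w=-\int_{S^2}\frac{\nu\cdot Dw(\rho\omega)\,\nu}{|\nu|}\,d\omega .$$
By (5.2), (5.3) and Taylor's formula, the last integrand equals
$$D_{rr}w+h\,(2D_{rr}w+\partial_rD_{rr}w^\pm)-2\nabla h\cdot D_{r\tau}w^\pm+O(\vartheta^{-2}h^2+|\nabla h|^2),$$
with coefficients evaluated on $S^2$.

The first term has mean zero. Integrate the third by parts, separately for the Lipschitz functions $\max(h,0)$ and $\min(h,0)$. For a harmonic $Y$ of degree $l$, (2.2) shows that the resulting coefficient of $h$ is
$$(2R'+R''-\Lambda s_l^\pm)Y=-(\Lambda-2)\alpha_lY$$
on both sides. Hence
$$\int_\Gamma\operatorname{div}_\Gamma w=\sum_l(l-1)(l+2)\alpha_l\langle h,\Pi_l\varphi\rangle+O(\vartheta^2\mathsf e^2). \tag{5.6}$$

Insert (5.5) and (5.6) into (5.4), and use $\sigma\le\vartheta$. By (3.1), the linear terms give $bL-\sigma A$ in degrees $l\ge2$. In degree one, the feedback (1.2) cancels $bm_1^\downarrow\Pi_1(z\Pi_2h)$ and leaves $-\sigma\Pi_1h$. This proves (5.1). ∎

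## 6. Energy estimates and proof of Theorem 1

Consider the Galerkin systems $\partial_th=\Pi_{\le n}\mathcal F(h)$ with $h(0)=\Pi_{\le n}h_0$. Suppose that at some time
$$E_\vartheta:=[h]_{-1}+[h]_4$$
is sufficiently small for some $\vartheta\in(0,1]$ with $\vartheta\ge\sigma$. Note that $|h|_4\lesssim\mathsf e\lesssim E_\vartheta$. We claim that at this time, uniformly in $n$,
$$\tfrac12\tfrac d{dt}\|h\|_W^2+c\sigma\|h\|_{H^{-1/2}}^2\le C\vartheta^6\mathsf e^2E_\vartheta, \tag{6.1}$$
$$\tfrac12\tfrac d{dt}\|h\|_{H^4}^2+c\sigma\|h\|_{H^{9/2}}^2\le5b\kappa\|h\|_{H^4}^2+C\|h\|_{H^{7/2}}^2+C\vartheta^{-4}\mathsf e^3. \tag{6.2}$$

Inequality (6.1) follows from Lemma 5(1) and Proposition 7. For (6.2), use Lemma 5(2) and the standard transport commutator estimate, for $k=3,4$:
$$|\langle\mathbf v\cdot\nabla f,f\rangle_{H^k}|\lesssim\big(\|\mathbf v\|_{W^{1,\infty}}\|f\|_{H^k}+\|\mathbf v\|_{H^k}\|\nabla f\|_\infty\big)\|f\|_{H^k}. \tag{6.3}$$
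With Proposition 6 this gives
$$\vartheta^4|\langle N(h),h\rangle_{H^4}|\lesssim\mathsf e^3+\sigma[N^{\rm c}]_{7/2}[h]_{9/2}\lesssim\mathsf e^3+\frac\sigma\vartheta\,\mathsf e\,[h]_{9/2}^2 .$$
The last term equals $\mathsf e\,\sigma\vartheta^4\|h\|_{H^{9/2}}^2$ and is absorbed by the dissipation. This proves (6.2).

**Existence.** Suppose $E_{\vartheta(t)}$ stays small on $[0,T]$, uniformly in $n$, for a continuous positive function $\vartheta(t)\in[\sigma,1]$. The approximations are then bounded in $L^\infty_tH^4\cap W^{1,\infty}_tH^{5/2}$, so a subsequence converges in $C_tH^{7/2}$. By Proposition 6, $\mathcal F:H^{7/2}\to H^{5/2}$ is continuous on the relevant balls. The limit is therefore a solution, and it inherits the bounds.

**Uniqueness.** Suppose another solution $h'$ agrees with $h$ at time $t_0$, and fix $\vartheta=\vartheta(t_0)$. Shortly after $t_0$, both satisfy $|\cdot|_{7/2}\le\delta$ with $\delta$ small. For $d=h-h'$, Lemma 5(2), Proposition 6(1),(2) and (6.3) give
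$$\tfrac12\tfrac d{dt}\|d\|_{H^3}^2+c\sigma\|d\|_{H^{7/2}}^2\le C_\vartheta\|d\|_{H^3}^2+C\delta\sigma\|d\|_{H^{7/2}}^2 .$$
Gronwall's inequality and continuation give $d=0$. Both arguments include the case $\sigma=0$.

**Proof of Theorem 1.** Take $\vartheta=\sigma$ and put
$$\mathcal E=K_0\sigma^{-6}\|h\|_W^2+[h]_4^2,\qquad\mathsf D=[h]_{-1/2}+[h]_{9/2}.$$
By interpolation, $\mathsf e\lesssim\min(E_\sigma,\mathsf D)$, and for every $\eta>0$,
$$[h]_4^2\le\eta[h]_{9/2}^2+C_\eta[h]_{-1/2}^2 .$$
Add $K_0\sigma^{-6}$ times (6.1) to $\sigma^4$ times (6.2). For $K_0=K_0(\lambda)$ large, we get
$$\mathcal E'+c\mathsf D^2\le CE_\sigma\mathsf D^2 .$$
Now $\mathcal E\asymp E_\sigma^2$ and $\mathsf D^2\gtrsim\sigma E_\sigma^2$. If $\delta_0$ is small, a continuity argument gives $E_\sigma(t)\le CE_0e^{-c\sigma t}$ for all $t$.

Existence and uniqueness follow as above, and the $L^\infty$ bounds follow from (4.1). Integrating $|\ell(h)|\lesssim\|h\|_{H^{-1}}\le\sigma^3E_\sigma$ in time gives the statement about $\mathbf c(t)$. ∎

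## 7. Proof of Theorem 2

From now on $0\le\sigma\le\frac12$ and $\vartheta=\vartheta(t)=e^{-b\kappa t}$. Constants may depend on $g$.

### 7.1 Reduction to the linear flow

This step is a bootstrap in the manner of Guo and Strauss [11]. For the Galerkin solutions with datum $\varepsilon g$, put
$$Z^2=\|h\|_W^2+\vartheta^{10}\|h\|_{H^4}^2\asymp\vartheta^6E_\vartheta^2 .$$
The derivative of $\vartheta^{10}$ exactly cancels the term $5b\kappa\|h\|_{H^4}^2$ in (6.2). Also
$$\vartheta^{10}\|h\|_{H^{7/2}}^2=\vartheta^7[h]_{7/2}^2\lesssim\vartheta Z^2 .$$
So, while $\vartheta\ge\sigma$ and $\vartheta^{-3}Z$ is small,
$$Z'\le C(\vartheta+\vartheta^{-3}Z)Z .$$
We have $\int_0^\infty\vartheta\,dt\lesssim1$ and $\int_0^t\vartheta^{-3}\lesssim\vartheta(t)^{-3}$. When $\vartheta\ge\vartheta_*$,
$$\delta:=\varepsilon\vartheta^{-3}\le K^{-3}.$$
For $K$ large, a continuity argument gives $Z\lesssim\varepsilon$ on this whole interval, with a constant independent of $K$. By Section 6, the solution exists there, is unique, and satisfies $E_\vartheta\lesssim\delta$.

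The same construction with $N=0$ gives the global solution of
$$\partial_tf=(bL-\sigma A)f,\qquad f(0)=g .$$
This linear flow is a contraction in $\|\cdot\|_W$. The bound on $Z$ and interpolation give
$$\|f(t)\|_{H^r}\lesssim\vartheta^{-1-r}\qquad(-1\le r\le4,\ t\ge0). \tag{7.1}$$

Let $d=h-\varepsilon f$. Proposition 7 gives
$$\|d(t)\|_W\le\int_0^t\|N(h)\|_W\lesssim\varepsilon^2\vartheta^{-3}.$$
Thus $[d]_{-1}\lesssim\delta^2$, while $[d]_4\lesssim\delta$. By interpolation and (4.1),
$$\vartheta^{-1}\|d\|_\infty+\|\nabla d\|_\infty\lesssim|d|_3\lesssim\delta^{6/5}. \tag{7.2}$$
The upper bounds in Theorem 2 follow from $E_\vartheta\lesssim\delta$. For $K$ large, the lower bounds follow from (7.2) and the next proposition.

**Proposition 8.** There is $K_1$ such that, whenever $K_1\sigma\le\vartheta(t)\le1/K_1$,
$$\|f(t)\|_\infty\gtrsim\vartheta^{-2},\qquad\|\nabla f(t)\|_\infty\gtrsim\vartheta^{-3}.$$

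### 7.2 Proof of Proposition 8

Choose a family $Y_l$ as in (3.1), with $l\ge l_0=\max(2,m)$, to which $g$ is not orthogonal. Set $y_l=W_l^{1/2}\langle f,Y_l\rangle$. Use the time $\tau=b\kappa t$, so that $\vartheta=e^{-\tau}$. Then
$$y_l'=(Jy)_l-\frac{\sigma a_l}{b\kappa}y_l,\qquad(Jy)_l=j_ly_{l+1}-j_{l-1}y_{l-1}. \tag{7.3}$$
Here $j_{l_0-1}=0$, and for $l\ge l_0$,
$$0<j_l=\kappa^{-1}\zeta_l\,(m_l^\downarrow m_{l+1}^\uparrow)^{1/2}=\tfrac12(l+1)+O(l^{-1}).$$
In particular,
$$j_l^2-j_{l-1}^2=\tfrac12l+O(1). \tag{7.4}$$
Carleman's criterion [12] says that a Jacobi matrix with $\sum1/j_l=\infty$ is essentially self-adjoint. So the closure of $J$ generates a unitary group on $\ell^2$, which is the flow (7.3) for $\sigma=0$.

*Step 1: $J$ has no eigenvalues.* We use the classical Turán determinant argument for Jacobi matrices. After the substitution $y_l=i^lv_l$, an eigenvector would give a nonzero real $v\in\ell^2$ and $\eta\in\mathbb R$ with
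$$j_lv_{l+1}+j_{l-1}v_{l-1}=\eta v_l .$$
Put $T_l=j_l^2(v_l^2+v_{l+1}^2)-\eta j_lv_lv_{l+1}$. The recurrence gives
$$T_l-T_{l-1}=(j_l^2-j_{l-1}^2)v_l^2 .$$
Two consecutive $v_l$ cannot vanish. So for large $l$,
$$T_l=\tfrac14l^2\big(1+O(l^{-1})\big)(v_l^2+v_{l+1}^2)$$
is positive and nondecreasing. By (7.4),
$$T_{l+1}-T_{l-1}\ge(2/l-C/l^2)\,T_{l-1}.$$
Hence $T_l\gtrsim l$, and $v_l^2+v_{l+1}^2\gtrsim1/l$. This contradicts $v\in\ell^2$.

*Step 2: a virial inequality.* Define
$$n_k=\sum l^ky_l^2,\qquad I=-2\sum j_ly_ly_{l+1},\qquad\Psi=n_1+I .$$
Then $|\Psi|\lesssim n_1$ and $n_0\lesssim1$. By (7.1), $n_2\lesssim\|f\|_{L^2}^2\lesssim e^{2\tau}$.

Differentiate using (7.3). In $I'$ the terms $y_ly_{l+2}$ cancel, and we find
$$n_1'=I+O(\sigma n_2),\qquad I'=2\sum(j_l^2-j_{l-1}^2)y_l^2+O(\sigma n_2).$$
By (7.4), $\Psi'\ge\Psi-C_1-C_1\sigma e^{2\tau}$. For $\tau\ge\tau_0$ this gives
$$e^{-\tau}\Psi(\tau)\ge e^{-\tau_0}(\Psi(\tau_0)-C_1)-C_1\sigma e^\tau . \tag{7.5}$$

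For $\sigma=0$, $\Psi$ is unbounded above on $[0,\infty)$. Otherwise $n_1'=\Psi-n_1$ would keep $n_1$ bounded. A fixed finite set of coordinates would then carry half of the conserved mass $n_0>0$ at all times. But $J$ has no eigenvalues, so by Wiener's theorem the time average of each $y_l^2$ tends to zero. This is a contradiction.

Fix $\tau_0$ with $\Psi(\tau_0)\ge C_1+2$ for $\sigma=0$. By Duhamel's formula, $y(\tau_0)$ changes by $O(\sigma)$ in $\ell^2$ when $\sigma>0$. Since $n_2(\tau_0)$ is uniformly bounded, $\Psi(\tau_0)\ge C_1+1$ for small $\sigma$.

Take $K_1$ large. In the range of the proposition we then have $\tau\ge\tau_0$, $\sigma\le K_1^{-2}$ and $\sigma e^\tau\le K_1^{-1}$. So (7.5) gives $n_1\gtrsim\vartheta^{-1}$. Since $n_2\ge n_1^2/n_0$,
$$\|f(t)\|_{L^2}\gtrsim\vartheta^{-1}. \tag{7.6}$$

*Step 3: concentration.* Let $\theta$ and $\phi$ be the polar and azimuthal angles. The linear flow contracts $\|\cdot\|_W$, and it commutes with time translations and with rotations about $e_3$. Therefore
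$$\|\partial_tf\|_{H^{-1}}+\|\partial_\phi f\|_{H^{-1}}\lesssim1 .$$
Also $\sigma\|Af\|_{H^{-1}}\lesssim\sigma/\vartheta\le1$, so $\|Lf\|_{H^{-1}}\lesssim1$. By Lemma 5(3), $\operatorname{div}(f\nabla z)$ is bounded in $H^{-1}$. So is $\operatorname{curl}(f\nabla z)=\pm\partial_\phi f$. The Hodge decomposition on $S^2$ gives
$$\|f\sin\theta\|_{L^2}=\|f\nabla z\|_{L^2}\lesssim1 .$$

For any $M>0$, split the sphere at $\sin\theta=M\vartheta$. This gives
$$\|f\|_{L^2}^2\lesssim M^2\vartheta^2\|f\|_\infty^2+M^{-2}\vartheta^{-2}.$$
With $M$ large and fixed, (7.6) yields $\|f\|_\infty\gtrsim\vartheta^{-2}$.

Finally, $|f|\ge\frac12\|f\|_\infty$ on a geodesic disc of radius $\|f\|_\infty/(2\|\nabla f\|_\infty)$. This radius is at most $\pi/2$, because $f$ has mean zero. Hence
$$\|f\|_\infty^2\lesssim\|f\|_{L^2}\|\nabla f\|_\infty .$$
By (7.1), $\|\nabla f\|_\infty\gtrsim\vartheta^{-3}$. This proves Proposition 8 and Theorem 2. ∎

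## 8. Proof of Corollary 3

Let $t_*$ be the time at which $\vartheta(t_*)=\vartheta_*$.

(1) Theorem 1 gives the upper bound. Theorem 2 at $t_*$, where $\vartheta_*=K\sigma$, gives the lower bound.

(2) Here $\vartheta_*=K\varepsilon^{1/3}$. Theorem 2 gives $\|\nabla h(t_*)\|_\infty\ge c$ and $\|h(t_*)\|_\infty\lesssim\varepsilon^{1/3}$. Any sphere close to the interface must therefore have its centre close to $\mathbf c(t_*)$. At some point, the normal to the interface differs from the radial direction about that centre by a fixed angle. So the interface is a fixed $C^1$ distance from every sphere.

(3) If $\varepsilon\le c\sigma^4$, Theorem 1 keeps $\|h\|_{C^2}\lesssim\varepsilon\sigma^{-4}$ small, so the drop stays convex.

Conversely, suppose the drop is convex at $t_*$, and put $d=\|\rho-1\|_\infty$. Since $\Omega_h$ contains the ball of radius $1-d$ about the origin,
$$\frac{\rho^2}{\sqrt{\rho^2+|\nabla\rho|^2}}=x\cdot n\ge1-d .$$
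Thus $\|\nabla h\|_\infty^2\lesssim\|h\|_\infty$. By Theorem 2 this forces $\varepsilon\lesssim\vartheta_*^4\lesssim\sigma^4+\varepsilon^{4/3}$. For small $\varepsilon$ it follows that $\varepsilon\lesssim\sigma^4$. ∎
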